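\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assume}[thm]{Assumption}
\numberwithin{equation}{section}
\def\pp{\partial}\def\eps{\varepsilon}\def\vs{\varsigma}
\def\sa{\mathsf a}\def\sbb{\mathsf b}\def\sm{\mathsf m}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\one{\mathbf 1}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\begin{document}
\title[Singularities for the Loglog-Euler equation]{Finite time singularities for the Log-Euler and Loglog-Euler equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical solutions of the 2D active scalar equation with velocity $u=\nabla^\perp\Delta^{-1}P(\Lambda)\theta$ are known to be global when $\int^\infty dr/(r\log r\,P(r))=\infty$. This paper shows that, for symbols of logarithmic type, the condition is also necessary. If the integral converges, then for every $m$ some compactly supported $C^m$ datum on $\mathbb R^2$ blows up in finite time. There is no boundary and no force. In particular, the range $\gamma\le1$ found by Chae, Constantin and Wu for the Loglog-Euler equation is optimal, and the Log-Euler equation develops singularities for every positive exponent.
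\end{abstract}
\maketitle

\section{Introduction and statements of the main results}

This paper is concerned with the breakdown of classical solutions of
\begin{equation}\label{eq}
\pp_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\Delta^{-1}P(\Lambda)\theta,\qquad x\in\mathbb R^2,
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$. The choice $P=1$ gives the 2D Euler equation, and $P(r)=r$ gives the surface quasi-geostrophic equation. We consider the following symbols.

\begin{assume}\label{as}
The function $P$ has these properties:
\begin{enumerate}
\item $P$ is continuous and nondecreasing on $[0,\infty)$, and smooth and positive on $(0,\infty)$;
\item $|r^nP^{(n)}(r)|\le C_n\,rP'(r)$ for $n\ge1$ and large $r$;
\item $r\log r\,P'(r)/P(r)$ has a finite limit as $r\to\infty$.
\end{enumerate}
\end{assume}

The main examples are the Loglog-Euler and the Log-Euler symbols
$$
P(r)=\big(\log(1+\log(1+r^2))\big)^\gamma,\qquad P(r)=\big(\log(1+r^2)\big)^\gamma .
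$$

Chae, Constantin and Wu \cite{CCW} introduced \eqref{eq}. They proved that the Loglog-Euler equation with $0\le\gamma\le1$ is globally well posed in $L^1\cap L^\infty\cap B^s_{q,\infty}$ for $s>1$, $q>2$. Elgindi \cite{El} and Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} extended global regularity to symbols satisfying the Osgood condition
\begin{equation}\label{osg}
\int_2^\infty\frac{dr}{r\log r\,P(r)}=\infty .
\end{equation}
Whether classical solutions can break down when \eqref{osg} fails has remained open. The closest result is that of Miao, Tan, Xue and Xue \cite{MTXX}. Following \cite{KRYZ}, they found singular \emph{patches} on the \emph{half-plane} under hypotheses similar to ours. For power symbols see also \cite{Zl,CDLM}. The wall is essential in \cite{MTXX}, as it is in the example of Kiselev and \v Sver\'ak \cite{KS}. For the Euler equation in the plane, sustained double exponential growth is known for smooth data of infinite energy \cite{CZ}.

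Our result is the converse of the regularity theorem, in its original setting.

\begin{thm}\label{main}
Let $P$ obey Assumption \ref{as}, and suppose that the integral in \eqref{osg} converges. For every integer $m\ge3$ there is $\theta_0\in C^m_c(\mathbb R^2)$ for which the classical solution of \eqref{eq} has a finite maximal time $T_*$. Moreover,
$$
\int_0^{T_*}\|\nabla u\|_{L^\infty}\,dt=\infty,\qquad \sup_{t<T_*}\|\theta(t)\|_{C^\alpha}=\infty\quad\mbox{for every }\alpha>0 .
$$
\end{thm}

Thus \eqref{osg} is the exact threshold for these symbols. Together with \cite{CCW}, the theorem gives the following.

\begin{cor}
Let $\gamma\ge0$, $s>1$ and $2<q\le\infty$. All solutions of the Loglog-Euler equation with data in $L^1\cap L^\infty\cap B^s_{q,\infty}$ are global if and only if $\gamma\le1$. For the Log-Euler equation this holds if and only if $\gamma=0$.
\end{cor}

The datum depends on $m$. We do not obtain a single $C^\infty$ datum, and we do not claim that the singularity is stable.

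We now describe the mechanism. Suppose that $\theta$ is the indicator function of a quadrant over $n$ scales near the radius $e^{-S}$. It then creates a hyperbolic flow of strength $nP(e^S)$, as in \cite{BC,KS}. To persist, the quadrant needs a very thin front along the inflow axis, which is exactly where the flow thickens fronts (compare \cite{HR}). A wall acts as a front of thickness zero. In the plane we renew the front by a cycle of four steps.
\begin{enumerate}
\item A piece of the front passes through the stagnation point along the outflow axis, and the flow thins it.
\item A pattern arriving along the inflow axis turns this piece through a right angle. It leaves the piece tangent to the stable manifold to a high order $M$.
\item A very weak smooth perturbation, present from the start, bends the piece slightly.
\item The flow compresses the piece, and the bend becomes a new quadrant at the radius $e^{-MS}$.
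\end{enumerate}
One cycle takes a time $C/P(e^S)$. These times are summable exactly when \eqref{osg} fails.

Several ideas come from earlier work. The evolution of a corner scale by scale appears in \cite{EJ}, and corners of patches fed along the stable direction in \cite{De}. Tangencies of high order are used to amplify small perturbations in \cite{GTS}. Cascades of successive layers go back to \cite{CM}, and their preparation in the initial datum to \cite{OA,ABC}. Section \ref{s2} adapts estimates from the theory of patches \cite{BeC}, and Section \ref{s52} uses a breakthrough argument in the spirit of \cite{KNV}.

Section \ref{s2} bounds the velocity near a thin front, and Section \ref{s3} designs the turning pattern. Section \ref{s4} constructs the solutions and reduces Theorem \ref{main} to Proposition \ref{key}, which is proved in Section \ref{s5}. Appendix \ref{app} collects standard facts.

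\section{Bounds for the velocity near a thin front}\label{s2}

This section records the estimates for the Biot--Savart law that we use. Put $\ell(s)=P(e^s)$, and call $s=\log(1/|x|)$ the \emph{level} of $x$. After multiplying $\theta$ by a constant, we have $u=K*\theta$ with
$$
K(x)=-\mathsf k(|x|)\,x^\perp/|x|^2,\qquad \mathsf k(e^{-s})=\ell(s)\big(1+O(1/s)\big)
$$
(Appendix \ref{app}). Fix an even cutoff $\chi\ge0$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Set $K_d=\chi(|x|/d)K$.

We identify $\mathbb R^2$ with $\mathbb C$ and let the origin move with a fluid particle, so that $u(0)=0$. Define the \emph{strain} $A(s)\in\mathbb C$ by requiring that the symmetric part of $\nabla(K-K_{e^{-s}})*\theta(0)$ be the map $x\mapsto-A(s)\bar x$. Suppose that $|\theta|\le2$, and let $\ell$ bound $\ell(\cdot)$ on the levels involved. Taylor expansion of the far field and \eqref{ker} give
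\begin{equation}\label{lin}
|u(x)+A(s)\bar x|\le C\ell|x|\big(1+\big|s+\log|x|\big|\big),\qquad |\pp_s^nA|\le C_n\ell\quad(n\ge1).
\end{equation}
Suppose next that, on the annulus $e^{-s-1}<|x|<e^{-s}$, the function $\theta$ is the indicator of a sector $\phi_1<\arg x<\phi_2$ plus multiples of indicators of half-planes, up to an error of mean size $\delta$. Polar coordinates then give
\begin{equation}\label{quad}
\pp_sA=\ell(s)\big(q(\phi_1,\phi_2)+O(\delta+1/s)\big),\qquad q(\phi_1,\phi_2)=\tfrac12\big(e^{2i\phi_1}-e^{2i\phi_2}\big).
\end{equation}
In the linear flow $\dot x=-A\bar x$, the angle $\phi=\arg x$ and the radius satisfy
\begin{equation}\label{ang}
\dot\phi=-\im(Ae^{-2i\phi}),\qquad \tfrac d{dt}\log|x|=-\re(Ae^{-2i\phi}).
\end{equation}

The near field is treated at unit scale. Let $H$ be an odd kernel supported in the unit disc, with $|\nabla^nH|\le C_n\ell|x|^{-1-n}$. Let $0<\alpha\le\frac14$, and write $\|\cdot\|_\alpha$ and $\|\cdot\|_{1,\alpha}$ for the H\"older norms. Given $\Gamma$ with $\|\Gamma'\|_\alpha\le C$, let $\one_\Gamma$ be the indicator of the region above its graph, and put
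$$
U[\Gamma](x_1)=H*\one_\Gamma\big(x_1,\Gamma(x_1)\big),\qquad z(x)=x_2-\Gamma(x_1).
$$

\begin{prop}\label{near}
{\rm(a)} $\|U[\Gamma]\|_{1,\alpha}\le C\ell/\alpha$. If $p'$ has bounded derivatives of all orders and $\Gamma=p+g$, then $\|U[p]\|_{C^n}\le C\ell$ and
$$\|(U[\Gamma]-U[p])'\|_\alpha\le C\ell\|g'\|_\alpha/\alpha.$$

{\rm(b)} Let $Z$ be a closed set on which $|z|\le\tau\le1$ and $|z(x)-z(x')|\le\tau|x-x'|^\alpha$. Let $0\le\Theta\le1$ be locally constant off $Z$, with $\Theta=1$ for $z>\tau$ and $\Theta=0$ for $z<-\tau$. Then $\mathcal R(x)=H*\Theta(x)-U[\Gamma](x_1)$ satisfies
$$\|\mathcal R\|_{C^\alpha(Z)}\le C\ell\tau/\alpha.$$

{\rm(c)} If in addition $\operatorname{dist}(x,Z)\ge c\,\tau^{1/(1-\alpha)}$, then $|H*\Theta(y)-H*\Theta(x)|\le C\ell|x-y|/\alpha$ for all $y$.
\end{prop}

\begin{proof}
Write $\delta_h\Gamma=\Gamma(x_1+h)-\Gamma(x_1)$ and $H_r=\chi(|x|/r)H$. Comparing $\Gamma$ with its tangent and using that $H$ is odd, we get
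\begin{equation}\label{canc}
\Big|\int(H-H_r)(h,\delta_h\Gamma+c')\,dh\Big|\le C\ell/\alpha\qquad\mbox{for }|c'|\le Cr.
\end{equation}

(a) We have $U[\Gamma]'=\int H(h,\delta_h\Gamma)\,\delta_h\Gamma'\,dh$. For two points at distance $r$, split this integral at distance $4r$. The near part and the variation of the kernel contribute $C\ell r^\alpha/\alpha$. The remaining term is the increment of $\Gamma'$ times the integral in \eqref{canc}. The same argument applies with $\delta_hg'$ in place of $\delta_h\Gamma'$. The terms containing $\delta_hp'=O(h)$ have bounded integrands and are estimated directly.

(b) For $x\in Z$ we have $\mathcal R(x)=H*(\Theta-\one_{\Gamma+z(x)})(x)$. By hypothesis, the support of $\Theta-\one_{\Gamma+z(x)}$ meets $B(x,h)$ in measure at most $C\tau h^{1+\alpha}$. This bounds $|\mathcal R|$. Now let $r=|x-x'|$. The kernel $H_{4r}$ contributes $C\ell\tau r^\alpha/\alpha$ at each of the two points. The variation of $H-H_{4r}$ contributes $C\ell\tau r\int_r^1h^{\alpha-2}dh$. Replacing $z(x)$ by $z(x')$ costs $C\ell|z(x)-z(x')|/\alpha$, by \eqref{canc}.

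(c) Let $r=\operatorname{dist}(x,Z)$. The function $\Theta$ is constant on $B(x,r)$. On $B(x,h)$ with $h\ge r$, it differs from the indicator of a half-plane through $x$ on a set of relative measure at most $C(h^\alpha+(r/h)^{1-\alpha})$. The gradient of each dyadic piece of $H$ annihilates such half-planes. Summing over the scales above $|x-y|$ gives the claim.
\end{proof}

\section{Two problems for linear flows}\label{s3}

This section designs the pattern that turns the front and the corrections that flatten it.

Consider \eqref{ang} with a strain $B(t)=1+O(e^{-|t|})$. There is one solution $\phi_s$ that tends to $0$ at $+\infty$, and one solution $\phi_u$ that tends to $\pi/2$ at $-\infty$. Call a solution $\phi$ \emph{admissible} if
\begin{equation}\label{adm}
\max(\phi_s,\phi_u-\pi)<\phi<\min(\phi_u,\phi_s+\pi),
\end{equation}
that is, if it runs from $0$ to $\pi/2$. In view of \eqref{quad}, a front made of two passing rays at each level is modelled by
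\begin{equation}\label{model}
\pp_\vs B=q(\phi_+,\phi_-),\qquad B(0,t)=1,
\end{equation}
where $\phi_\pm(\vs,\cdot)$ are admissible for $B(\vs,\cdot)$. We regard the values $\phi_\pm(\vs,0)$ as controls. Piecewise constant controls can be smoothed with an arbitrarily small change in $B$.

\begin{prop}\label{turn}
There are smooth controls and a number $\vs_*>0$ such that $0<\phi_u-\phi_s<\pi$ for $\vs<\vs_*$, while $\phi_u-\phi_s=\pi$ and $\pp_\vs(\phi_u-\phi_s)>0$ at $\vs=\vs_*$.
\end{prop}

\begin{proof}
\emph{Step 1: a bounded interval.} Work on $[-1,1]$ with $\phi_u(-1)=\pi/2$ and $\phi_s(1)=0$, and define admissibility by \eqref{adm}. Let $\mathcal A\subset C([-1,1])$ be the closure of the set of strains reachable from $1$. Consider the path that raises $B$ from $1$ to $100$ and then runs through $100e^{2ic(t+1)}$, $0\le c\le3\pi/8$. At its end $\phi_u(1)>\pi$.

Let $B$ be within $1/10$ of this path. It has an invariant expanding cone, so none of its transition matrices is a rotation. Hence, for independent solutions $v,w$ of $\dot x=-B\bar x$, the quotient $\zeta=w/v$ describes a simple arc in a half-plane.

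The real span of the available fields $q$ contains in its closure the functions $i/\overline{(w-yv)}{}^{\,2}$, for $y$ in an interval. If a measure annihilates them, we obtain a measure $\varrho$ on the arc with $\re\int(\zeta-y)^{-2}d\varrho=0$ on that interval. The arc and its mirror image do not separate the plane. So the Cauchy transform of $\varrho$ plus its conjugate reflection vanishes almost everywhere, and $\varrho=0$. The span is therefore dense.

The fields $q$ and $-q$ are both available, so from any such $B\in\mathcal A$ one can move within $\mathcal A$ in a dense set of directions. Apply Ekeland's principle on $\mathcal A$ to the distance from a nearby point of the path. It shows that this point belongs to $\mathcal A$. Hence the whole path does, and we fix controls that reach $\phi_u-\phi_s>\pi$.

\emph{Step 2: the whole line.} Let $h_0$ equal $1$ on $[-1,1]$, equal $H_0$ for $|t|\ge2$, and be linear in between. Start from $B=h_1+e$, where $h_1\ge h_0$ is real, $h_1=h_0$ on $[-2,2]$, and $\|e\|_{L^2}$ is small. Use the controls of Step 1. On $[-1,1]$ the evolution is close to the previous one. Outside this interval $\phi_+-\phi_-$ decays at a rate at least $ch_0$, so $\|q\|_{L^1(|t|>1)}\le CH_0^{-1/2}$. For large $H_0$, the values $\phi_u(-1)$ and $\phi_s(1)$ therefore stay close to $\pi/2$ and $0$. We again reach $\phi_u-\phi_s>\pi$.

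\emph{Step 3: reaching $h_1+e$.} By scaling $t$ and $\vs$, we may start from $B=N+H_0$. Choose $\phi_+(-t_\vs)=\phi_-(t_\vs)=\pi/4$. In a first stage, let $t_\vs$ fall linearly from $2$ to $1$ on a $\vs$-interval of length $H_0-1$. In a second stage, let it fall from $2L$ to $L$ on an interval of length $N$.

Write $B=p+e$, where $\pp_\vs p=-\one_{|t|<t_\vs}$. The final $p$ is a function $h_1$ as in Step 2, and $p_0=\min p\ge1$ throughout. Linearizing \eqref{ang} gives
$$
\pp_\vs e=-\one_{|t|<t_\vs}\big(i\mathcal K\im e+\mathcal Q\big)+r,\qquad \mathcal K(t,t')=\exp\Big(-2\Big|\int_t^{t'}p\,\Big|\Big).
$$
Here $\|\mathcal Q\|_{L^2}\le Cp_0^{-3/2}\|e\|^2_{L^2}$ and $|r|\le C\exp(-p_0||t|-t_\vs|)$. The operator $\mathcal K$ is nonnegative on $L^2$, with norm at most $1/p_0$.

The $\vs$-primitive of $r$ has $L^2$ norm $O(H_0/N)$ in the first stage and $O_N(L^{-1/2})$ in the second. So $\|e\|_{L^2}=O(H_0/N)$ after the first stage. In the second stage, for fixed $N$, Gronwall's inequality with a slowly varying weight gives $\|e\|_{L^2(|t|>L/2)}\to0$ as $L\to\infty$. The cutoff in front of $\mathcal K$ may thus be dropped in the $L^2$ estimate, and $\mathcal K$ has the favourable sign. Since $\int p_0^{-3/2}d\vs\le2$, the final $e$ is arbitrarily small if first $N$ and then $L$ are large.

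\emph{Step 4: transversality.} Stop at the first $\vs$ where $\phi_u-\phi_s=\pi$. Let $v$ be the solution of $\dot x=-B\bar x$ with angle $\phi_u$ and $|v(0)|=1$. Let $w$ be a solution with admissible angle and $\det(w,v)=1$. Then $|v|\asymp e^{-|t|}$, and $\zeta=w/v$ satisfies $|\zeta|\asymp-\im\zeta\asymp e^{2|t|}$. Define
\begin{equation}\label{mu}
\mu(y)=\int_{\mathbb R}\log|1-y/\zeta(t)|\,dt,\qquad \mu''(y)=-\re\int(y-\zeta)^{-2}dt .
\end{equation}
For $\xi>0$, the transform $\widehat{\mu''}(\xi)$ is a nonzero multiple of $\xi\int e^{-i\xi\zeta}dt$. This integral behaves like $\log(1/\xi)$ as $\xi\to0$. Hence $\widehat{\mu''}(\xi)\ne0$ for small $\xi\ne0$.

The variation of \eqref{ang} is
\begin{equation}\label{var}
\tfrac d{dt}\big(|v|^2\delta\phi\big)=-\im\big(\bar v^2\,\delta B\big).
\end{equation}
So the field $i/\overline{(w-yv)}{}^{\,2}$ changes $(\phi_u-\phi_s)(0)$ at the rate $\mu''(y)$, which is not identically zero. Some pair of constant controls therefore gives a positive rate. We switch to this pair shortly before the crossing.
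\end{proof}

From now on $v$, $w$ and $\mu$ refer to $\vs_*$. Let $\mu_{a,b}(y)$ be $\pm\mu((y-a)/b)$ minus its tangent line at $y=0$, with one fixed choice of sign. To a finite disjoint union of half-strips $\{y_1>a,\ b<y_2<b'\}$ with $b>0$, we associate the function $\sum\int_b^{b'}\mu_{a,y_2}\,dy_2$.

\begin{prop}\label{fing}
Let $M\ge3$ be odd and $C_*>0$. For either sign there is a continuous family $\Sigma_\nu$, $\nu=(\nu_2,\dots,\nu_{M-1})\in[-1,1]^{M-2}$, of such unions whose functions $\mu_\nu$ satisfy:
\begin{enumerate}
\item $\mu_\nu^{(M)}(0)>0$, and $\nu_k\mu_\nu^{(k)}(0)>0$ whenever $|\nu_k|=1$;
\item if $\mu_\nu^{(k)}(0)=0$ for all $k<M$, then $\mu_\nu(y)/y>0$ for $y\ne0$, and the limit of this quotient at infinity exceeds $C_*$.
\end{enumerate}
\end{prop}

\begin{proof}
For small $\upsilon>0$, let $\mathcal X$ be the space of functions $f$ with $f(0)=f'(0)=0$ and $(1+|y|)^{-\upsilon}f^{(n)}\in C_0(\mathbb R)$ for $1\le n\le M+1$. We claim that positive combinations of the $\mu_{a,b}$ are dense in $\mathcal X$.

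Let a functional be nonnegative on all $\mu_{a,b}$. The function $\int\mu_{a,b}\,\chi(a/L)\,da$ has first derivative $O(\log^2L)$ and higher derivatives $O(L^{-1}\log^2L)$. It therefore tends to $0$ in $\mathcal X$, and the functional vanishes on every $\mu_{a,b}$. Viewed as a distribution acting on $f'$, it has a continuous Fourier transform, which vanishes wherever $\widehat{\mu''}(b\xi)\neq0$ for some $b$. The functional is thus zero, and the claim follows.

Since $\mu\to+\infty$ at both ends, there is $a_0$ such that $\varphi(y)=\mu_{a_0,1}(y)/y$ equals $c+O(|y|^{-1/2})$ at infinity, with $c>0$. Also $\varphi=O(|y|)$ at $0$. For $N'\ge N$ and $w_i=2^{\upsilon\min(i,N)}$, put
$$
\rho(y)=\sum_{i=0}^{N'}w_i2^i\mu_{2^ia_0,2^i}(y)=y\sum_{i=0}^{N'}w_i\,\varphi(2^{-i}y).
$$
For $|y|\asymp2^n$ we have $\rho/y\ge c\sum_{i\le n'}w_i-Cw_{n'}$, where $n'=\min(n,N')$. If $\upsilon$ is small and $n'$ is large, this is at least $\frac c2\sum_{i\le n'}w_i$. As $N\to\infty$, the function $\rho$ converges locally smoothly to a limit $\rho_\infty$.

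Choose $\rho_0\in C_c^\infty$ such that $\rho_\infty+\rho_0$ equals $y^M$ near $0$ and has the sign of $y$ everywhere. At each vertex $\nu$ of the cube, approximate $\rho_0+\epsilon\chi(y)\sum\nu_ky^k$ within $\epsilon^2$ by a positive combination. Interpolate the weights multilinearly in $\nu$, and add $\rho$. For small $\epsilon$ and then large $N$, the sum has property (1) and the sign property in (2). For $|y|>2^N$ we use here that the correction has bounded slope.

We may assume that all weights are positive and all values of $b$ are distinct. Replace each term of weight $W$ by a half-strip of width $\epsilon'W$, where $\epsilon'$ is small and independent of $N'$. Finally take $N'$ so large that the slope at infinity exceeds $C_*$.
\end{proof}

\section{Construction of the solutions and proof of Theorem \ref{main}}\label{s4}

This section builds, for each large $J$, a smooth solution that reaches the $J$-th generation before a fixed time. We may assume that all $C_c^\infty$ data have global solutions, since otherwise the theorem is proved.

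\subsection{Constants and schedule}
We choose, in this order,
$$
M\ (\mbox{odd}),\quad \beta^{-1},\quad C_*,\quad R_0,\quad T_0,\quad \eta^{-1},\quad S_1,\quad J_0,
$$
each large in terms of $P$, $m$ and the preceding ones. The constant $C_0$ is independent of all of them, while $C$ and $c$ may depend on $M$. The symbol $o(1)$ refers to $S_1\to\infty$. Constants in $o(1)$, and in bounds by $\log S$ or by fractional powers of $S$, may depend on $M,\dots,\eta$.

Put $S_j=M^{j-1}S_1$, $S_j^\flat=S_j/M^3$, $r_j=e^{-S_j}$ and $\ell_j=\ell(S_j)$. We drop the index $j$ when we discuss one generation. The failure of \eqref{osg} means that $\sum1/\ell_j<\infty$.

Generation $j$ exists for $t\ge t_j$, where $t_1=\dots=t_{J_0}=0$. It has two \emph{depths} $n_j^+(t)\ge n_j^-(t)\ge0$. The intended strain at level $s$ is
$$
\Omega(s,t)=\eta^{3/2}S_1\ell_1+\sum_{t_j\le t}\ell_j\,\big|[S_j+n_j^-,S_j+n_j^+]\cap(-\infty,s]\big| .
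$$
We write $\omega_j=\Omega(S_j,t)$. When no level is indicated or implied, $\Omega$ means $\Omega(\infty,t)$.

For $j\ge J_0$, the interval $[t_j,t_{j+1}]$ consists of the stages below. Each of (S2)--(S4) begins with a pause of length $\omega^{-1}\log^2S$. The depths rise and fall at speeds between $\omega/8$ and $\omega/4$.
\begin{itemize}
\item[(S1)] $n^\pm=10\log S$ until $\tilde t=t_j+\omega^{-1}\log S$. Then both are reset to $0$.
\item[(S2)] $n^-=0$, while $n^+$ rises to $\eta S$, stays there, and returns to $0$. The integral of $\Omega$ over this stage is $10S_{j+1}$.
\item[(S3)] $n^+=n^-$ rise to $\vs_j/\eps$, which they reach at a time $t^-$. Then both are reset to $0$. Here $\eps=\ell/\omega(t^-)$, and $\vs_j$ is a parameter with $|\vs_j-\vs_*|\le\beta e^{-2T_0}$. The time $t^-$ does not depend on $\vs_j$. Put $t^*=t^-+T_0/\omega$ and $t^+=t^*+T_0/\omega$.
\item[(S4)] $n^-=0$, while $n^+$ rises to $\eta S$, stays there, and falls to $\eta^{3/2}S$ at time $t_{j+1}$. The integral $\cL=\int_{t^+}^{t_{j+1}}\Omega$ satisfies
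$$\big(1+\tfrac2{M-1}\big)\cL=S_{j+1}-S_j-2S^\flat_{j+1}.$$
\end{itemize}
For all $j\ge1$ and $t\ge t_{j+1}$ we set
$$n^-_j=0,\qquad n_j^+=\eta^{3/2}S_j\big(1+\eta\ell_j(t-t_{j+1})\big)^{-2}.$$

By induction, $t_{j+1}-t_j\le C/(\eta\ell_j)$ and $\omega_j\asymp\eta^{3/2}S_j\ell_j$ on $[t_j,t_{j+1}]$. The rising and falling periods contribute only $O(\eta^{1/2}S)$ to $\int\Omega$, so the plateaus can be adjusted as required. Thus $T=\lim t_j$ is finite, and $T\to0$ as $J_0\to\infty$. Assumption \ref{as}(3) gives $\ell_j\sum_{i\ge j}1/\ell_i=S_j^{o(1)}$. Hence on all of $[t_j,T]$, apart from the resets,
\begin{equation}\label{sched}
\omega_j\ge S_j^{0.99}\ell_j,\qquad \int_{t_j}^T\omega_j\le C\eta^{1/2}S_j,\qquad |\dot n_j^\pm|\le\omega_j/4 .
\end{equation}

Several equations below are solved backward in time, before anything is known about the solution. We therefore \emph{truncate} certain quantities to stated bounds. This means that, at each time, we replace them by the nearest point of the corresponding closed convex set in a weighted $L^2$ norm. The truncations will turn out to be inactive.

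In the near field we freeze $\mathsf k$ below the radius $e^{-20S_{j+1}}$, so that Proposition \ref{near} applies. This changes velocities by $O(e^{-19S_{j+1}})$.

\subsection{The arms}
Generation $j$ has two \emph{arms}. They are graphs $x_2=\Gamma(x_1)=x_1f^\pm(s,t)$ over $x_1=e^{-s}>0$. The coordinates are rotated by $(j-1)\pi$ for the arm $+$ and by $j\pi$ for the arm $-$. The inner and outer ends are
$$
\rho^\pm(t)=re^{-n^\pm},\qquad R(t)=R_j\exp\Big(-2\int_{t_j}^t\omega\Big).
$$
We take $R_j=re^{2S^\flat}$ for $j\le J_0$. The other $R_j$ are defined below.

At $x=(x_1,\Gamma(x_1))$, with $d=x_1/10$, put
$$
W=(K-K_d)*\theta(x)+K_d*\one_\Gamma(x)-K*\theta(0)+A(s)\bar x,
$$
and let $V=(-W_1,\ W_2-fW_1)/x_1$. Writing $A=a+ib$, we require
\begin{equation}\label{arm}
f_t+(a+bf+V_1)f_s=2af-b(1-f^2)+V_2-F,
\end{equation}
$$
F=2\beta a\big[\chi_1(\log(\rho^\pm/x_1))-\chi_1(\log(x_1/R))\big].
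$$
Here $\chi_1$ increases from $0$ to $1$ on $[0,\frac1{10}]$, and the first term of $F$ is omitted during (S1). Between the ends, \eqref{arm} says that the graph moves with the velocity $-A\bar x+W$.

We cut off $V$ smoothly outside $S-4S^\flat\le s\le S+n^\pm$, and freeze $A$ smoothly outside $S-4S^\flat\le s\le S+n^+$. With $\kappa_j=\sum_{i\le j}S_i^{-0.1}$, the strain in \eqref{arm} is truncated to the derivative bounds in \eqref{lin} and to
\begin{equation}\label{cone}
\begin{gathered}
|\arg A|\le2\kappa_j,\qquad |a-\Omega|\le\eta^{1/2}\Omega,\\
|A(s)-A(S)|\le\ell S^{0.7}\quad\mbox{for }s\le S.
\end{gathered}
\end{equation}
In (S3), after the pause, the first two bounds are replaced by $|A-\Omega|\le\beta^2\Omega$.

We solve \eqref{arm} backward from the final time $\tilde t_J$, where $f=F/2a$. At $t^-$ we keep $f$ for $s\le S$ and prescribe it anew for $s\ge S+1$, interpolating in between. To describe the new graphs, write
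$$
x=\mathsf l\,\big(y_1v(-T_0)+y_2w(-T_0)\big),\qquad \mathsf l\,R_0|v(-T_0)|=\beta\rho^+(t^--0).
$$
\begin{itemize}
\item For $|y_2|\ge2R_0$ we take $f^\pm=\tan\phi_\pm(\eps(s-S),-T_0)$.
\item For $|y_2|\le R_0$ the arms follow the lines $y_1=\pm R_0$ as far as their inner ends. Beyond these ends $f=\beta$.
\item The arm $+$ makes a detour around each half-strip of $\Sigma_{\nu_j}$, where $\nu_j$ is another parameter.
\end{itemize}
The pieces are joined smoothly. The detours are rounded very slightly, independently of $T_0$, so that the arm is a smooth graph. For large $T_0$ the new data satisfy $\|f\|_{C^2}\le C\beta$.

\subsection{The core}
For $J_0\le j<J$ and $\tilde t\le t\le t_{j+1}$, the \emph{core} is a disc $|x|\le\lambda(t)$ with coordinates $X+iY=e^{-i\psi(t)}x/\lambda$. It carries a graph $Y=\Gamma(X)=p+g$. Here $p=\sum_{k=2}^Mc_kX^k$ and $g(0)=0$.

With $A=A(\log1/\lambda)$, define $\sa$, $\sbb$, $\sm$ and $\varpi$ by
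$$
\sa+\tfrac i2\sbb=-Ae^{-2i\psi},\qquad \dot\psi=\tfrac12\sbb+\varpi,\qquad \dot\lambda/\lambda=\sa-\sm .
$$
For $t>t^+$ this strain is truncated to $|A-\Omega|\le\beta^2\Omega$. The velocity in the core is modelled by
$$
\mathcal V=\big(\sm X+\sbb Y,\ (\sm-2\sa)Y\big)+\varpi(Y,-X)+\mathcal W+U[\Gamma](X)-U[\Gamma](0),
$$
where $U$ is formed with $K_{\lambda/4}$. The field $\mathcal W$ is the Taylor polynomial of degree $M$, without constant term and in core coordinates, of
$$
(K-K_{\lambda/4})*\theta+A\bar x+(K_{\lambda/4}-K_{4\lambda d_0})*(\Theta-\one_\Gamma).
$$
Its coefficients are truncated to size $C\ell$. The main part $\Theta$ of $\theta$ and the number $d_0$ are defined below.

Let $\mathcal N[\Gamma]=\mathcal V_2-\Gamma'\mathcal V_1$ on the graph, and let $\Pi$ take the Taylor polynomial of degree $M$. We require
\begin{equation}\label{core}
p_t=\Pi\,\mathcal N[p],\qquad g_t=\mathcal N[p+g]-\mathcal N[p].
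\end{equation}
The rate $\varpi=O(\ell)$ is chosen so that $p$ acquires no linear term. The equation for $g$ is extended beyond $|X|\le1$ by cutoffs. It is imposed only after a time $t''$ defined in Section \ref{s44}.

\emph{Before $t^+$} we solve forward, from $\psi=\pi/2$ and $p=0$. We take $\lambda=c_0\rho^+$ until $t^-$, and $\sm=\omega/T_0$ on $[t^-,t^+]$. The constant $c_0$ is a small multiple of $\beta/R_0$, chosen so that the core will miss the half-strips.

\emph{After $t^+$} we prescribe
$$
c_M=-h,\qquad h(t)=\min\Big(M^{-2},\ e^{T_0}\eps\exp\int_{t^+}^t\Omega\Big),
$$
and the equation for $c_M$ determines $\sm$. The radius jumps at $t^+$ so that the top coefficient of the polynomial is continuous in physical units. For this purpose $c_M(t^+-0)$ is truncated to be at most $-h(t^+)$.

The other quantities are solved backward from $t_{j+1}$. At that time $c_k=0$ for $k<M$, and $\psi-\pi$ is the polar angle of the arm $+$ of generation $j+1$ at the level $S_{j+1}+20\log S_{j+1}$. Put
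$$X_2=(\beta M^2)^{1/(M-1)},\qquad R_{j+1}=X_2\lambda(t_{j+1}).$$
The final value of $g$ is $\chi(X/3X_2)(\Gamma_{j+1}-p)$, where $\Gamma_{j+1}$ describes the two arms of generation $j+1$ in core coordinates.

Finally we define two tolerances. Let $\delta(\tilde t)=\eps$ and $\dot\delta=-2\sa\delta+C\ell$ before $t^+$, and let $\delta=h/100$ afterwards. Let $\delta_0(t_{j+1})=\exp(-20S^\flat_{j+1})$ and
$$
\frac{\dot\delta_0}{\delta_0}=\begin{cases}\big(2+\frac2{M-1}+M^{-4}\big)\Omega,&t>t^+,\\ C\omega,&t^-<t<t^+,\\ (M^{-4}-1)\Omega+\omega/4,&t<t^-.\end{cases}
$$
At $t^+$ the function $\delta_0$ jumps up by the factor $S$. Traced backward, it reaches $S^{-1/2}$ during (S2), and we keep it constant at earlier times. In the core we use
$$
\alpha=\frac{\sqrt{\log S}}S,\qquad d_0=\min\Big(\frac1{100},\ (\delta_0/\delta)^{1/(M+\frac12-\alpha)}\Big).
$$
For the arms we use $\alpha=S^{-1/2}$. In both cases $\ell/\alpha=o(\Omega)$ and $\alpha\ell S=o(\Omega)$.

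\subsection{The seeds}\label{s44}
The function $g$ will be produced by a small perturbation $\sigma_j$ of the datum. Put
$$
\cE=e^{S/M},\qquad Q=re^{-2\cL/(M-1)}\cE^2,\qquad \tau_*=r\delta_0(t^*).
$$
Then $Q\le r\cE^{-M}$ and $Qe^{-2\cL}=\tau_*\cE^{2+O(1/M)}$. Define $t'<t^*<t''$ by
$$\int_{t'}^{t^*}\Omega=\int_{t^*}^{t''}\Omega=20\log\cE.$$

We work in the rotating frame, without rescaling. Let $u^0$ be the field $\mathcal V$ in this frame, with $U[\Gamma]$ replaced by the two-dimensional field $K_{\lambda/4}*\one_p$. Put $\tilde\sa=\pp_1u_1^0(0)$. We truncate to $|u^0_1(0,x_2)|\le C\Omega|x_2|$ and $|\tilde\sa|\le C\Omega$. We also truncate to $|\tilde\sa-\Omega|\le\beta\Omega$ before $t^-$, and to $|\tilde\sa+\Omega|\le\beta\Omega$ after $t^+$. The field $(\tilde\sa x_1+u_1^0(0,x_2),-\tilde\sa x_2)$ has a flow of the form
\begin{equation}\label{flat}
x_1=E(t)\big(y_1+D(y_2,t)\big),\qquad x_2=y_2/E(t),
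\end{equation}
which we normalize to be the identity at $t^*$.

Let $\xi$ range over the nonzero frequencies of period $8Q$ and order at most $\cE^4$. Let $\varphi_\xi\ge0$ be a bump of mass one on $1\le S|\xi|y_2\le2$. Set
$$
\sigma^0=\chi\Big(\frac{y_1}{Q\cE^{10}}\Big)\sum_\xi c_\xi e^{i\xi y_1}\varphi_\xi(y_2),\qquad G=\chi\Big(\frac{y_1}{Q\cE^{10}}\Big)\sum_\xi G_\xi(t)e^{i\xi y_1}.
$$
Let $\widehat K(\xi,x_2)$ be the Fourier transform in $x_1$ of the second component of $K_{\lambda/4}$. The linear response of a straight front to $\sigma^0$ is given by $G_\xi(t')=0$ and
\begin{equation}\label{resp}
\dot G_\xi=-\widehat K(\xi/E,0)\,G_\xi+c_\xi\int\widehat K(\xi/E,y_2/E)\,e^{-i\xi D}\varphi_\xi\,dy_2 .
\end{equation}
Thus $G_\xi(t'')=\mathcal T_\xi c_\xi$ for some number $\mathcal T_\xi$.

To bound $\mathcal T_\xi$ from below, note that $|D|\le C(T_0)y_2E^{-2}$ and, at the frequencies in question,
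\begin{equation}\label{symb}
\begin{gathered}
\widehat K(\xi,x_2)=i\pi\operatorname{sgn}\xi\ \ell(\log|\xi|)\big(e^{-|\xi x_2|}+o(1)\big),\\
|\widehat K|+|\xi\pp_\xi\widehat K|\le C\ell/(1+|\xi x_2|).
\end{gathered}
\end{equation}
The times with $E^2>1/S$ fill an interval of length $\asymp\omega^{-1}\log S$. On it the phase in \eqref{resp} is nearly constant, except for a time $O(1/\omega)$. The remaining times contribute $O(\eps)$. Hence $|\mathcal T_\xi|\ge c\eps\log S\ge1/S$.

Write the graph of $g(t'')$ in the form $y_2=G^\sharp(y_1)$, ignoring $D$. We choose the $c_\xi$ so that $\sum G_\xi(t'')e^{i\xi y_1}$ is the Fej\'er sum of $\chi(y_1/2Q)G^\sharp$, without its constant term. On $[t',t'']$ we \emph{define} $g$ by the graph
$$x_2=\big(G(x_1/E,t)-G(0,t)\big)/E,$$
and we put $g=0$ before $t'$.

To obtain $\sigma_j$, place $\sigma^0$ in the plane at time $t'$ by \eqref{flat}, and pull it back to time $0$ by the true flow. Then truncate it to size $e^{-S_{j+1}}$ and mollify it at the scale $e^{-2C_0S_j}$. For $M\ge8C_0(m+1)$ we get
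\begin{equation}\label{cheap}
\|\sigma_j\|_{C^{m+1}}\le e^{-S_{j+1}/2}.
\end{equation}

\subsection{The datum and the fixed point}
We first define a function with values $0$ and $1$. Use the coordinates of the arm $+$ of generation $j\le J_0$.
\begin{itemize}
\item In the two vertical strips occupied by the arms, the function is $1$ above the arms and $0$ below them.
\item In the adjacent outer strips it is $1$ on the right and $0$ on the left.
\item In the adjacent inner strips it is $0$ on the right and $1$ on the left.
\end{itemize}
These rules are consistent because the coordinates alternate with $j$. The arms of generation $J_0$ are continued to the origin. We restrict this function to a small fixed disc and mollify it at the scale $e^{-3S_{J_0}}$. Call the result $\Theta_0$.

Let $\theta_B$ be smooth, odd in both variables, and supported in a fixed annulus. We normalize it so that its strain at the origin is $\omega_1$. The datum is
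$$
\theta^J_0=\theta_B+\Theta_0+\sum_{J_0\le j<J}\sigma_j .
$$
Let $\Theta$ be the transport of $\Theta_0$. The \emph{front} $Z(t)$ is the transport of the closure of $\{0<\Theta_0<1\}$, and it contains the origin.

Since $T$ is as small as we please in terms of $S_1$, the motion in $|x|\ge e^{-S_1/2}$ is negligible. The part $\theta_B$ only adds $-\omega_1\bar x+O(|x|)$ to the velocity near the origin. We ignore this outer region from now on.

The unknowns are $f_j^\pm,\psi_j,\lambda_j,p_j,g_j,\sigma_j,\vs_j$ and $\nu_j$. Given them, we solve \eqref{eq} with the datum $\theta_0^J$ and evaluate all the coefficients above. We then solve the resulting linear transport equations and ordinary differential equations. The results are truncated to
$$\|f\|_{1,\alpha}\le\tfrac1{10},\qquad \|g'\|_\alpha\le\tfrac1{10},\qquad |c_k|\le M^{-2}.$$
We update $\vs_j$ by subtracting $\psi(t^+-0)-\psi(t^++0)$. We update $\nu_{j,k}$ by adding the value of $c_k\lambda^{1-k}$ at $t^+-0$ minus its value at $t^++0$. Both parameters are then truncated to their ranges.

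This map is continuous for locally uniform convergence. For fixed $J$, its image is bounded and equicontinuous between the prescribed jump times. Schauder's theorem therefore gives a fixed point.

\begin{prop}\label{key}
At a fixed point the following statements hold for $t\le t_J$, with $N=2$.

{\rm(I)} No truncation is active. Down to the innermost arm or core we have $|A-\Omega|\le\beta^2\Omega$, except at the levels $s>S$ during $[t^-,t^+]$.

{\rm(II)} Consider the sector $\rho^\pm\le x_1\le R$, $|x_2|\le x_1$ of an arm. For points of $Z$ in it with $|x-x'|\le x_1/2$, the deviation $z=x_2-\Gamma(x_1)$ satisfies
$$
|z(x)|\le N\tau(x),\qquad |z(x)-z(x')|\le100N\tau(x)\Big(\frac{|x-x'|}{x_1}\Big)^\alpha,
$$
where $\tau=\frac\beta{100}x_1\big[(\rho^\pm/x_1)^3+(x_1/R)^3\big]$. In the coordinates of the arm $+$, we have $\Theta=1$ above both fronts and $\Theta=0$ below them.

{\rm(III)} From the time $\hat t=\tilde t+\omega^{-1}\log S$ on, for points of $Z$ in the core, the deviation $z=Y-\Gamma(X)$ satisfies
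$$
|z(x)-z(x')|\le N\big(\delta\,d^{M+\frac12-\alpha}+\delta_0\big)\Big(\frac{|x-x'|}\lambda\Big)^\alpha,
$$
where $d=\max(|X|,|X'|)$. Moreover $\Theta=1$ above the front and $\Theta=0$ below it.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{cheap}, the data $\theta_0^J$ are bounded in $C^{m+1}$. They are supported in a fixed disc, so a subsequence converges in $C^m$ to some $\theta_0$. By (II), $\|\nabla\theta^J(t_J)\|_{L^\infty}\ge c/r_J$, and $t_J<T$. If the solution with datum $\theta_0$ existed on $[0,T]$, continuous dependence would bound these gradients uniformly. Hence $T_*\le T$. The remaining assertions are the continuation criteria of Appendix \ref{app}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s5}

This section first estimates the backward equations, for which the truncations suffice. It then propagates (I)--(III) forward by continuity. The forward arguments are valid for $1\le N\le5$, and for any closed set $Z$ of particles that contains the front.

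Call a level \emph{ordinary} if it is at distance at least $C\log S$ from the levels of $R$, $r$, $\rho^\pm$ and $\lambda$.

\subsection{The backward equations}
By Proposition \ref{near}(a) and \eqref{sched}, the terms $V$ and $\pp_sA$ are $O(\ell S^{1/2})=O(S^{-0.49}\Omega)$ in $C^{1,\alpha}$. Along the backward characteristics of \eqref{arm}, the quantities $f$, $f_s$ and the H\"older quotients of $f_s$ are damped at the rate $2a+O(\beta\Omega)$.

Forward in time, $s$ increases along a characteristic at the speed $\Omega(1+O(\beta))$. This is faster than the inner end and slower than the outer end. So a characteristic that passes an end remains beyond it. We conclude that
\begin{equation}\label{ends}
\begin{gathered}
\|f\|_{1,\alpha}\le C\beta,\qquad f\le-\beta/2\quad\mbox{for }x_1\ge R,\\
f\ge\beta/2\quad\mbox{for }x_1\le\rho^\pm,\mbox{ except during (S1)}.
\end{gathered}
\end{equation}
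At ordinary levels between the ends, the influence of $F$ is $O(S^{-1})$. By \eqref{ang}, the cone $|\phi|\le\kappa_j$ is backward invariant under \eqref{cone}. Hence
\begin{equation}\label{flatarm}
\|f_s\|_\alpha\le S^{-0.4},\quad |f^+-f^-|\le S^{-0.4},\quad |\arctan f|\le\kappa_j+S^{-0.4}.
\end{equation}
The second bound refers to levels occupied by both arms. It is not claimed for $s>S$ during the last $\omega^{-1}\log S$ of (S3). The third bound is not claimed during (S3).

At time $t_j$, both $f_j^\pm$ equal one constant for $s\ge S+20\log S$, since the coefficients met by those characteristics do not depend on $s$. Now use the last bound in \eqref{cone}. For $x_1\le3R$, the functions $f_j^\pm$ differ from that constant by $O(S^{-1/4}+\beta x_1/R)$, locally in $C^{1,\alpha}$. For the exponent of the core we have $e^{C\alpha S}=S^{o(1)}$. So the final value of $g$ in the preceding core satisfies $\|g'\|_\alpha\le C\beta$.

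Next consider $t>t^+$. The equation for $\psi$ is backward stable near $\pi$. Therefore
$$|\psi-\pi|\le C\beta^2,\qquad \sa=-\Omega(1+O(\beta^2)),\qquad \sbb=O(\beta^2\Omega).$$
The coefficients of $p$ satisfy
\begin{equation}\label{ck}
\dot c_k=\big(-2\sa-(k-1)\sm\big)c_k+O\Big(\ell+|\sbb|\sum_{i<k}c_i^2\Big).
\end{equation}
The case $k=M$ gives
\begin{equation}\label{mrate}
(M-1)\sm=2\Omega-\dot h/h+O(\beta^2\Omega).
\end{equation}
The modes $k<M$ are then damped backward, so $|c_k|\le C\eps$. By \eqref{mrate} and the definition of $\cL$, we have $\log(R_{j+1}/r_{j+1})=2S_{j+1}^\flat+O(\beta S_{j+1})$. Thus, by \eqref{sched}, $re^{S^\flat}\le R(t)\le re^{3S^\flat}$ in every generation.

Finally, differentiate the equation for $g$. The function $g'$ is transported by a field with Lipschitz constant $C\Omega$ and amplified at the rate $-2\sa$. By Proposition \ref{near}(a), the other terms are $O(\beta^2\Omega+\ell/\alpha)\|g'\|_\alpha$ in $C^\alpha$. Hence, for $t\ge t''$,
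\begin{equation}\label{gdec}
\|g'(t)\|_\alpha\le C\beta\exp\Big(-(2-C\beta)\int_t^{t_{j+1}}\Omega\Big).
\end{equation}
In particular $|G^\sharp|+Q|(G^{\sharp})'|\le\tau_*\cE^3$ for $|y_1|\le4Q$. Summing over $\xi$ and using \eqref{sup}, we obtain
\begin{equation}\label{small}
|G|\le\tau_*\cE^8,\qquad |\sigma^0|\le\tau_*\cE^{13}/Q,\qquad \|K*\sigma_j(t)\|_{L^\infty}\le\tau_*\cE^{17}.
\end{equation}
The last bound holds at all times, and also for the kernels $K_d$. The second shows that $\sigma_j$ is not truncated.

\subsection{Propagation of the tolerances}\label{s52}
For each arm and for the core, consider the least constant $N$ in (II) or (III). We show that it does not increase while $1\le N\le5$. We use two facts proved later: no particle of $Z$ enters these regions (Section \ref{s53}), and the seeds are harmless (Section \ref{s55}).

It suffices to consider points or pairs at which the inequality is within a factor $2$ of equality. Such pairs are at distance at least $e^{-CS}$. By the log-Lipschitz bound, $|x-x'|^\alpha$ then changes at a rate $O(\alpha\ell S)=o(\Omega)$. Also, errors known only in $L^\infty$ cost a factor $e^{C\sqrt S}$ for the arms and $S^{o(1)}$ for the core.

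\emph{The arms.} Along a particle,
$$
\dot z=\big(a+O(\beta\Omega)\big)z+\mathcal R_2-\Gamma'\mathcal R_1,
$$
where the coefficient has local H\"older seminorm $O(\beta\Omega)$. If $3\rho^\pm\le x_1\le R/3$, Proposition \ref{near}(b) bounds $\mathcal R$ by $C\ell\tau/\alpha=o(\Omega)\tau$ in the scaled H\"older norm. Near the ends, \eqref{lin} and Proposition \ref{near}(a) give $C\ell x_1/\alpha$. This is again $o(\Omega)\tau$.

Both terms in the bracket defining $\tau$ grow along a particle at a rate at least $2.2\,\Omega$. The only exception is the second term at levels $s>S$, where it is negligible because $\eta S\ll S^\flat$. So $\dot\tau\ge1.1\,\Omega\tau$, and the claim follows.

\emph{The core.} Let $d_1=\max(d,d_0)$ and $\tau(d)=\delta d^{M+1/2}+\delta_0d^\alpha$. Suppose first that $d\le1/100$. In core units, split $K_{1/4}$ into $K_{4d_1}$ and $K_{1/4}-K_{4d_1}$. There are three contributions.
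\begin{itemize}
\item Proposition \ref{near}(b), at scale $d_1$, applies to $K_{4d_1}*\Theta$. The error is $C\ell/\alpha$ times the right side of (III).
\item By \eqref{canc}, the field $(K_{1/4}-K_{4d_1})*\one_\Gamma$ differs from its value on the graph by $z$ times a coefficient of size $C\ell/\alpha$.
\item The field $(K_{1/4}-K_{4d_1})*(\Theta-\one_\Gamma)$ has derivatives of order $M+1$ bounded by $C\ell\tau(d_1)d_1^{-M-1}$. Doubling $d_1$ changes its $k$-th Taylor coefficient by $C\ell\tau(d_1)d_1^{-k}$. Above $d_0$ these bounds increase geometrically for $k\le M$. So the field differs from its part of $\mathcal W$ by $O(\ell\tau(d_1))$ in the scaled Lipschitz norm. This also shows that $\mathcal W$ is not truncated.
\end{itemize}
The Taylor remainders of the far field and of $\mathcal N[p]$ are $O((\ell+|\sbb|\|p\|^2)|x/\lambda|^{M+1})$. If $d>1/100$, we simply bound the whole error by $C\ell$ in $C^{1/2}$.

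Along particles, $\dot d=\sm d+O(\mathsf e\,d_1)$, and $z$ is amplified at the rate $\sm-2\sa+O(\mathsf e)$. Here $\mathsf e=o(\Omega)$ before $t^+$, because \eqref{ck} gives $\|p\|\le C\delta=o(1)$. After $t^+$ we have $\mathsf e=C\beta^2\Omega$. So (III) persists provided that
\begin{align*}
\dot\delta&\ge\big(-2\sa-(M-\tfrac12)\sm+C\mathsf e\big)\delta+C\big(\ell+|\sbb|\|p\|^2\big),\\
\dot\delta_0&\ge(\sm-2\sa+C\mathsf e)\,\delta_0 .
\end{align*}
Before $t^+$, both inequalities hold by the definitions. Note that for $t<t^-$ we have $\sa=\Omega(1+O(\beta^2))$ and $\sm=\sa+\dot n^+$. After $t^+$, \eqref{mrate} leaves a margin $\sm/2$ in the first inequality. It absorbs the other terms because $h\ge e^{T_0}\eps$. The second inequality has the margin $M^{-4}\Omega$.

\subsection{Released particles and the strain}\label{s53}
Call a particle outside the sectors and the core \emph{released} if its direction makes an angle at least $\beta/4$ with the horizontal axis. For $t\ge t^+$ we also call it released if
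\begin{equation}\label{esc}
\operatorname{dist}(\arg x-\psi,\pi\mathbb Z)\ge\min\big(\beta,\ C_1\eps(1+\log(|x|/\lambda))\big),
\end{equation}
where $C_1=C_1(M)$ is large.

By \eqref{lin} and \eqref{ang}, the left side of \eqref{esc} grows at least at the exponential rate $\Omega/2$ until it reaches $\beta$. Thus every released particle approaches the vertical axis within a time $C\Omega^{-1}\log S$, and then moves outward.

Released particles do not return. In the cone $|x_2|\le x_1$, their level increases faster than that of the inner end and more slowly than that of the outer end. Before $t^-$, those coming from an arm stay outside the disc $|x|\le c\beta\rho^+$. After $t^+$, the quotient $|x|/\lambda$ increases at a rate at least $\sm-C\beta^2\Omega>0$.

A particle that leaves a sector is released, by \eqref{ends} and (II). A particle that leaves the core before $t^-$ is nearly vertical. One that leaves it after $t^+$ makes an angle at least $h/2$ with $\psi$, so it satisfies \eqref{esc}.

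Two transitions can be checked now.

At time $t_{j+1}$, the particles of the core with $|X|\ge X_2$ are released. Indeed, there both $p$ and $\Gamma_{j+1}$ have slope at most $-\beta/3$ as seen from the origin. For $|X|\le X_2$, the ratio of the first term of (III) to $\tau$ is at most $CX_2^{1/2}(x_1/R)^{M-7/2}$, and the second term is exponentially smaller than $\tau$. So (II) holds for generation $j+1$ with $N\le1$.

During (S1), the particles of $Z$ that lie inside the inner ends stay in $|x|\le rS^{-6}$. At time $\tilde t$, the front in $|x|\le r/10$ therefore lies within $rS^{-1}$ of a line of slope about $\beta$. By \eqref{lin}, it remains within $O(\eps r)$ of the image of this line under the linear flow. At time $\hat t$, this image has the direction $\psi+O(\eps)$. Since $\delta_0(\hat t)=S^{-1/2}$, statement (III) starts with $N\le1$, and the other particles are released. The transition at $t^+$ is treated in Section \ref{s54}.

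We now compute the strain, apart from the levels and times of the turn. Two released particles at the same ordinary level have spent the last $C\Omega^{-1}\log S$ near the vertical axis, within $C\log S$ levels of each other, or else they started there. Their angles obey the same contracting equation, up to an error $O(\ell\log S)$. So at that level all released particles lie within an angle $S^{-0.4}$ of one line. Under \eqref{cone}, this line is within $\kappa_j+S^{-0.4}$ of the vertical.

Since $\Theta$ is locally constant off $Z$, we may apply \eqref{quad}. If both arms or neither arm occupy the level, then $\pp_sA=O(\ell S^{-0.4})$. If only the arm $+$ does, then $\pp_sA=\ell(s)(q+O(S^{-0.4}))$, where by \eqref{flatarm}
$$
|\arg q|\le2\kappa_j+CS^{-0.4},\qquad \re q=1-o(1).
$$
The levels that are not ordinary contribute $O(\ell\log S)$. On the levels occupied by one arm we have $\ell(s)=\ell_j(1+O(\eta))$. This gives the second and third bounds in \eqref{cone}, with room to spare.

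For the first bound, note that the older generations supply a fraction at least $S^{-0.01}$ of $A$, with argument at most $2\kappa_{j-1}$. Hence
$$
|\arg A|\le2\kappa_j-cS^{-0.11}+CS^{-0.39}<2\kappa_j .
$$

\subsection{The turn}\label{s54}
\emph{Step 1: the strain.} Let $t^--\omega^{-1}\log S\le t\le t^+$ and $s=S+\vs/\eps$ with $0\le\vs\le\vs_j$. At an ordinary level the front consists, up to angles $o(1)$, of two rays and one line of released particles.

Before $t^-$ the rays are the arms. By \eqref{flatarm}, their angles solve \eqref{ang} up to $o(\omega)$, and that equation is backward stable there. After $t^-$, \eqref{lin} shows that each level moves linearly up to a relative error $o(1)$. By \eqref{quad}, the function $A/\omega$ and the two angles thus solve \eqref{model} up to $O(\eta^{1/2})$, with the data of the model at $t^-$. Gronwall's inequality in $\vs$ gives
\begin{equation}\label{follow}
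\big|A/\omega-B(\vs,\omega(t-t^*))\big|\le C(T_0)\,\eta^{1/2}.
\end{equation}
In particular $|A-\omega|\le Ce^{-T_0}\omega$ before $t^-$, as (I) requires.

\emph{Step 2: the shape of the thin front.} Put $E_0=\exp\int_{t^*}^t\sa$. By \eqref{follow}, $E_0\asymp e^{-\omega|t-t^*|}$. For a particle of the thin front through the origin, set $y_1=x_1/(\mathsf lE_0)$ and $y_2=-x_2E_0/\mathsf l$ in the rotating frame.

Let $T_0\to\infty$, with the later constants chosen accordingly, and keep $\omega(t-t^*)$ bounded. The coordinates above converge to those given by $x=\mathsf l(y_1v+y_2w)$. In the square $|y|\le cR_0$, the function $\theta$ converges in $L^1$ to the indicator of $\{y_2<0\}\cup\Sigma_\nu$, up to the rounding. Indeed, the particles released from the arms before $t^-$ have $|y_1|\ge R_0/8$.

By \eqref{lin}, a particle of the thin front in this square keeps its value of $y_1$ up to $o(1)$. The quantity $y_2/\eps$ is $O_{R_0}(E_0^2)$ at $t^-$ and changes at a rate $O_{R_0}(\omega E_0^2)$. We may therefore pass to the limit in its time integral. There are three contributions.
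\begin{itemize}
\item The half-plane produces no normal velocity.
\item The normal velocity is the $y_1$-derivative of the stream function, whose kernel is $-\ell\log|x|$ in the limit. So the half-strips contribute $\mu_\nu$, by \eqref{mu}. This fixes the sign in Proposition \ref{fing}.
\item The vorticity outside the square is at distance at least $c\,\mathsf lR_0E_0$. It contributes a smooth function $\tilde\mu$ with $|\tilde\mu^{(n)}|\le CR_0^{1-n}$ for $n\ge2$.
\end{itemize}
We normalize $\tilde\mu(0)=\tilde\mu'(0)=0$. At $t^+$ we obtain, uniformly for $|y_1|\le cR_0$,
\begin{equation}\label{mel}
y_2/\eps=\mu_\nu(y_1)+\tilde\mu(y_1)+c'y_1+\mbox{(an arbitrarily small error)} .
\end{equation}

On the other hand, $\delta(t^+-0)\le C\eps E_0^{-2}$. So (III) says that, near $y_1=0$, the quantity $y_2/\eps$ is the rescaled polynomial $-p$ plus $O(|y_1|^{M+1/2})+o(1)$. The constant here does not depend on $R_0$ or $T_0$. Compare the two descriptions on a short interval. It follows that $c'$ is arbitrarily small, and that the coefficients of this polynomial are arbitrarily close to the Taylor coefficients of $\mu_\nu+\tilde\mu$.

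\emph{Step 3: matching.} By Proposition \ref{fing}(1), $-c_M(t^+-0)\asymp\eps e^{2T_0}$. Hence the radius drops at $t^+$ by a factor $\asymp e^{-T_0/(M-1)}$. The backward coefficients $c_k=O(\eps)$, $k<M$, are then negligible in the units of \eqref{mel}.

If $|\nu_{j,k}|=1$, Proposition \ref{fing}(1) shows that the update moves $\nu_{j,k}$ strictly inward. If $\vs_j-\vs_*=\pm\beta e^{-2T_0}$, then Proposition \ref{turn} and \eqref{follow} give $\pm(\psi(t^+-0)-\pi)\ge c\beta$. Since $|\psi(t^++0)-\pi|\le C\beta^2$, the update again points strictly inward.

At the fixed point the parameters are therefore interior. So $\psi$, and the polynomial in physical units, are continuous at $t^+$. In the smaller core, the first term of (III) has the coefficient $O(he^{-T_0/(2M-2)})$. Thus (III) restarts with $N\le1$.

\emph{Step 4: all other particles are released.} We verify \eqref{esc} at $t^+$.

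By Step 3, $\nu_j$ is close to the set in Proposition \ref{fing}(2). On the thin front with $|y_1|$ small, the term $-hX^M$ dominates outside the new core. For the other points with $|y_1|\le cR_0$, formula \eqref{mel} shows that $y_2/(\eps y_1)$ is bounded below independently of $T_0$. Here we use $|\tilde\mu|\le Cy_1^2/R_0$, with $C_*$ and $R_0$ large. These particles make an angle $\gtrsim\eps e^{2T_0}$ with $\psi$. The particles on the boundaries of the half-strips are nearly vertical.

It remains to treat the particles with $|y|\ge cR_0$ at time $t^*$. Let $s_0=\log1/(\mathsf lR_0)$. For $s\le s_0+C$, solve \eqref{ang} with the strain $A(s,\cdot)$. Let $\phi_u(s,\cdot)$ be the solution equal to $\pi/2$ at $t^--\omega^{-1}\log S$. Let $\phi_s(s,\cdot)$ be the solution equal to $\psi(t^+)-\pi$ at $t^+$. Define the gap
$$
\mathcal G(s)=\pi+\phi_s(s,t^*)-\phi_u(s,t^*).
$$
Consider a particle that is at level $s$ at time $t^*$. By \eqref{lin}, its angle obeys the same equation up to $C\ell(1+\omega|t-t^*|)$. In \eqref{var} this error is multiplied by a weight that decays exponentially. So, modulo $\pi$, its angle at $t^*$ lies between $\phi_s+c$ and $\phi_u+C\eps$.

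Apply the same comparison on $[t^*,t^+]$ to the particle of the thin front with $y_1=cR_0$. With \eqref{mel}, this gives $\mathcal G(s_0)\ge(cC_*-C)\eps$.

Next use \eqref{quad}, \eqref{var} and the transversality in Proposition \ref{turn}. They give $\pp_s\mathcal G\le-c\eps$ when $s\le s_0-C$ and $\vs$ is near $\vs_*$. For $|s-s_0|\le C$ we have $|\pp_s\mathcal G|\le C\eps$, and for smaller $\vs$ we have $\mathcal G\ge c$. None of these constants depends on $C_*$, $R_0$ or $T_0$. For large $C_*$ we conclude that
$$
\mathcal G(s)-C\eps\ge c\min\big(1,\ \eps(1+|s_0-s|)\big).
$$
By time $t^+$, the angle between the particle and $\psi$ is at least
$$c\min\big(1,\ e^{2T_0}\eps(1+|s_0-s|)\big).$$
This implies \eqref{esc}.

Finally we check (I) just after $t^+$. The levels with $\vs\ge\vs_*-e^{-T_0}$ contribute at most $Ce^{-T_0}\omega$ to $A$. At the other levels, the two rays are within $Ce^{-T_0}$ of one line, and the line of older particles is thin. Both are released and remain thin. So $|A-\omega|\le C(\beta)e^{-T_0}\omega$. After a time $C\omega^{-1}\log S$, which is shorter than the pause, Section \ref{s53} applies again.

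\subsection{The seeds}\label{s55}
By \eqref{small}, the velocity of $\sigma_j$ is exponentially smaller than the tolerances of all arms $i\le j$ and of all cores $i<j$. The same is true for the core $j$ outside $[t',t'']$, since there $\lambda\delta_0\ge\tau_*\cE^{19}$. The effect of the seeds on \eqref{quad} is negligible by \eqref{cheap}. Three points remain.

\emph{Step 1: the seed arrives intact.} Let $x(t)$ be a trajectory that lies in the support of $\sigma^0$ at time $t'$. We claim that it has never been \emph{close to the front}. By this we mean one of the following:
\begin{itemize}
\item it is within $c\tau^{1/(1-\alpha)}$, in local units, of a particle of $Z$ in a sector or a core;
\item it is within $S^{-3}|x|$ of any other particle of $Z$;
\item it is in $|x|\le rS^{-8}$ during an interval $[t_i,\hat t_i]$.
\end{itemize}
In each case we could add the particle to $Z$, and the preceding arguments would continue to apply with $N\le5$. At time $t'$ it would then be outside the core, or satisfy (III). But it lies in the core, at a height at least $Q\cE^{-5}$ above the front. This proves the claim.

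Now apply \eqref{lin} at scales above $|x|$ and Proposition \ref{near}(c) at smaller scales. Near released particles only $O(\log S)$ of the smaller scales contribute. Apart from the velocity of the seeds, we obtain for all $y$
\begin{equation}\label{plip}
|u(y)-u(x(t))|\le C_0\,\Omega\big(\log1/|x(t)|,t\big)\,|y-x(t)| .
\end{equation}
The integral of $\Omega$ over $[0,t_j]$ is at most $15S_j$. At time $t'$, \eqref{flat} shows that $x$ makes an angle at least $c(T_0)$ with the vertical, while $\arg A=o(1)$. Traced backward to $t_j$, the particle therefore approaches the horizontal axis and moves outward at a rate at least $\Omega/2$. This period contributes at most $3\log(1/|x(t')|)\le12S_j$.

The seeds do not affect this bound. Suppose that the flow is $e^{CS_{i+1}}$-Lipschitz at $x(0)$ up to a time in $[t_i,t_{i+1}]$. Then the sum of the seeds has a comparable pointwise Lipschitz constant at $x(t)$, and its size is at most $2e^{-S_{J_0}}$. It thus adds at most $Ce^{-S_{J_0}}S_{i+1}\ell_i$ to the constant in \eqref{plip}. The integral of this over $[t_i,t_{i+1}]$ is $o(S_i)$.

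After enlarging $C_0$, the flow from $0$ to $t'$ is therefore $e^{C_0S_j}$-Lipschitz at $x(0)$. So the mollification changes the seed at time $t'$ by a relative amount at most $\cE^{-M}$, and enlarges its support negligibly.

\emph{Step 2: the seed produces $g$.} Let $t'\le t\le t''$. The polynomial $p$ is tangent to the axis, and $g$ and $z$ are $O(e^{-S_{j+1}})$ for $|X|\le Q\cE^{C_0}/\lambda$. So in the disc $|x|\le Q\cE^{C_0}$, the true velocity differs from the generator of \eqref{flat} by at most $\Omega Q\cE^{C_0-M}$. Gronwall's inequality over this interval costs $\cE^{C_0}$. Hence the transported seed equals $\sigma^0$, in the coordinates \eqref{flat}, up to a relative error $\cE^{C_0-M}$.

Equation \eqref{resp} is the equation for $g$ in \eqref{core} with the normal velocity of the seed added, after two simplifications.
\begin{itemize}
\item We replace $p$ by $0$, freeze the smooth coefficients at $X=0$, and drop the terms quadratic in $g$. The relative error is at most $\cE^{C_0}(|X|+\cE^{-M})$.
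\item We commute the envelope $\chi$ with the multipliers. By \eqref{symb}, the relative error is at most $\cE^{-9}$.
\end{itemize}
On this interval $E\lambda\delta_0\ge\tau_*\cE^{-1/10}$, and $|G|\le\tau_*\cE^8$. If $|X|\le\cE^{-C_0-20}$, the errors are therefore at most $\cE^{-1/2}\Omega\delta_0$. For larger $|X|$ they are absorbed by the first term of (III). Indeed, that term is at least $\cE^{-(C_0+21)(M+1)}$, while the errors are at most $\Omega\cE^{-M^2}$. So Section \ref{s52} applies on $[t',t'']$.

At $t''$ we pass from $G$ to $G^\sharp$. For $|y_1|\le Q$, Fej\'er's estimate for Lipschitz functions bounds the difference by $\tau_*\cE^{-1/2}$. For $|y_1|\ge Q$, both functions are at most $\cE^8e^{-2\cL}|y_1|$. In the same coordinates, the choice of $Q$ makes the first term of (III) at least $\cE^{M/2}e^{-2\cL}|y_1|$. Thus $N$ increases by $o(1)$ only.

\emph{Step 3: the seed leaves.} At $t''$, by \eqref{flat}, the support of the seed makes an angle at least $c(T_0)$ with the horizontal, and $\arg A=o(1)$. Its distance from the origin is much larger than $R_{j+1}$. It approaches the vertical axis and moves outward. It therefore never meets the sectors or cores of later generations, for which it belongs to the far field.

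All the bounds assumed in the continuity argument have been recovered, with $N\le1+o(1)$. This completes the proof of Proposition \ref{key}. \qed

\appendix
\section{The kernel and the local theory}\label{app}

This appendix records the standard facts used above.

Decompose the symbol $(P(|\xi|)-\ell(s))\,\xi^\perp/|\xi|^2$ into dyadic pieces and use Assumption \ref{as}(2). For large $s$ and $n\ge1$ this gives
\begin{equation}\label{ker}
|\mathsf k(e^{-s})-\ell(s)|+|\pp_s^n\mathsf k(e^{-s})|\le C_n\int_1^\infty e^{-|s-s'|/2}\ell'(s')\,ds'+C_ne^{-s/2}.
\end{equation}
The right side is $O(\ell(s)/s)$, and its integral up to $s$ is $O(\ell(s))$. The latter fact bounds the antisymmetric part of the truncated velocity gradient in \eqref{lin}. Away from the origin, $K$ is smooth and bounded. Splitting the kernel at a small radius $d$ also gives
\begin{equation}\label{sup}
\|K*f\|_{L^\infty}\le CP(1/d)\big(d\,\|f\|_{L^\infty}+d^{-1}\|f\|_{L^1}\big).
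\end{equation}

Since $P(r)\le C(1+r)^{1/2}$, the usual commutator estimate gives, for $m\ge3$,
$$
\tfrac d{dt}\|\theta\|_{H^m}\le C\big(\|\nabla u\|_{L^\infty}+\|\nabla\theta\|_{L^\infty}\big)\|\theta\|_{H^m}.
$$
The difference of two compactly supported solutions obeys a linear estimate in $L^2$. Together with interpolation, these estimates give local existence and uniqueness. They also give continuous dependence in $C^1$, for data that converge in $H^m$ and have a common compact support.

If $\int\|\nabla u\|_{L^\infty}dt$ is finite, then $\nabla\theta$ stays bounded and the solution continues. Finally, $P$ grows more slowly than any power, so $\|\nabla u\|_{L^\infty}\le C_\alpha\|\theta\|_{C^\alpha\cap L^1}$ for every $\alpha>0$.

\end{document}
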